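\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}\newcommand{\HH}{\mathbb H}
\newcommand{\LL}{\mathbb L}\newcommand{\BB}{\mathbb B}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}\newcommand{\fk}{\mathfrak k}\newcommand{\fl}{\mathfrak l}
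\newcommand{\fm}{\mathfrak m}\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\nor}{nor}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\rad}{rad}

\begin{document}
\title[Non-maximal torus actions on semisimple quotients]{Rigidity of non-maximal torus actions on quotients of semisimple groups, and rational approximation of leafwise measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the ergodic probability measures of an arbitrary diagonalizable group of class-$\cA'$ on a compact $S$-arithmetic quotient of any semisimple group. All of their entropy comes from homogeneous pieces and from algebraic factors of rank one. The same holds in $\Q$-rank one for measures that are not confined to a parabolic subgroup, and on $\SL_n(\Z)\backslash\SL_n(\R)$ under a non-resonance condition. This extends a theorem of Einsiedler and Lindenstrauss on forms of $\SL_2^k$. An example of positive entropy shows that some restriction on the $\Q$-rank or on the acting group is necessary.
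\end{abstract}
\maketitle

\section{Introduction}

\subsection{Historical background}
One diagonalizable element acting on a homogeneous space has a vast supply of invariant measures, but two independent commuting elements should have few in common. This expectation originates with Furstenberg \cite{Fu}. Katok and Spatzier \cite{KS} and Margulis \cite{Ma} turned it into conjectures; see \cite[Conj.~4]{Li21} for an $S$-arithmetic version. These predict that an ergodic measure is essentially homogeneous unless the action has an algebraic factor that is not of higher rank, as in the example of Rees described in \cite{EK03}.

Since Rudolph's theorem \cite{Ru}, progress has relied on positive entropy. The high entropy method \cite{EK03,EK05} and the low entropy method \cite{Li06,EL08} led to the theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL} on the full diagonal group of $\SL_n(\R)$. Einsiedler and Lindenstrauss then classified joinings \cite{EL19}, and proved a structure theorem for all semisimple groups when the acting group is a maximal split torus in a product of local factors \cite{EL15}.

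Much less is known without maximality. An asymmetry between the entropies of opposite weights forces unipotent invariance \cite{EL18}. The only classification we know of that allows an arbitrary higher rank group on a semisimple quotient is \cite[Thm.~1.3]{EL23}, also due to Einsiedler and Lindenstrauss. It treats $\Q$-almost simple forms of $\SL_2^k$ and $\PGL_2^k$. That paper mentions plans to consider further cases, but we are not aware of a sequel. Here we treat groups of every type.

\subsection{Statement of the main result}
Let $S\ni\infty$ be a finite set of places of $\Q$, let $\Q_S=\prod_{v\in S}\Q_v$, and let $\cO_S$ be the ring of $S$-integers. For $\Q$-groups $\GG,\HH,\dots$ we write $G,H,\dots$ for the groups of $\Q_S$-points. Let $\Gamma<\GG(\Q)$ be commensurable with $\GG(\cO_S)$, and let $G$ act on $X=\Gamma\backslash G$ by $g.x=xg^{-1}$.

Following \cite{EL19,EL23}, a closed abelian subgroup $A<G$ is of \emph{class-$\cA'$} if it is simultaneously diagonalizable, its real eigenvalues are positive, and for each prime $p\in S$ its $p$-adic eigenvalues are integer powers of one number of absolute value $\neq1$. The \emph{weights} of $A$ in a representation over $\Q_v$ are the homomorphisms $A\to\R$ given by $\log|\cdot|_v$ of the eigenvalues. The \emph{rank} of $A$ on a subgroup that it normalizes is the dimension of the span of its weights on the Lie algebra. For semisimple $\GG$, the group $A$ has \emph{higher rank} if its rank on $G$ is at least two; equivalently, it contains a discrete copy of $\Z^2$.

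Throughout, $\mu$ is an $A$-invariant and ergodic probability measure on $X$. It has \emph{positive entropy} if $h_\mu(a)>0$ for some $a\in A$.

\begin{definition}
A \emph{hull} of $\mu$ is a pair $(\HH,g)$, with $\HH\le\GG$ a connected $\Q$-subgroup and $g\in G$, such that $gAg^{-1}<H$ and $\mu(\Gamma Hg)=1$, and with $\dim\HH$ as small as possible. We call $\mu$ \emph{Zariski dense} if $\HH=\GG$.
\end{definition}

For a parabolic $\Q$-subgroup $\BB$ with unipotent radical $\BB_u$, let $B^1$ consist of the elements of $B$ that preserve the Haar measure of $B_u$.

\begin{theorem}[Semisimple groups]\label{main}
Let $\GG$ be a connected semisimple $\Q$-group whose $\Q$-almost simple factors have $\Q$-rank at most one. (This holds whenever $X$ is compact.) Let $A<G$ be any closed subgroup of class-$\cA'$, and let $\mu$ be an $A$-invariant and ergodic probability measure with hull $(\HH,g)$. Then one of the following holds.
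\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item\label{red} \textup{\bf (Reductive)} The group $\HH$ is reductive and $\Gamma Hg$ has finite volume. Moreover $\HH=\HH_I\HH_R\HH_Z$ is an almost direct product of connected, possibly trivial, $\Q$-subgroups, the first two semisimple, such that:
\begin{itemize}
\item[\textup{(I)}] $\mu$ is invariant under a finite index subgroup of $g^{-1}H_Ig$;
\item[\textup{(R)}] $gAg^{-1}$ has rank one on each $\Q$-almost simple factor of $\HH_R$;
\item[\textup{(Z)}] every element of $A$ has zero entropy for the image of $\mu$ in the arithmetic quotient of $\HH/\HH_I\HH_R$.
\end{itemize}
\item\label{par} \textup{\bf (Parabolic)} The space $X$ is not compact, and $\mu(\Gamma B^1g')=1$ for a proper parabolic $\Q$-subgroup $\BB$ and some $g'\in G$ with $g'Ag'^{-1}<B^1$. If $\GG$ is $\Q$-almost simple, this orbit is compact. Suppose further that the almost simple factors of $\GG$ over each $\Q_v$, $v\in S$, have rank at most one, that $A$ has higher rank, and that $\mu$ has positive entropy. Then $g'$ can be chosen so that $\mu$ is invariant under $g'^{-1}Lg'$ for a nontrivial $\Q$-subgroup $\LL\le\BB_u$.
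\end{enumerate}
\end{theorem}

The shape of \ref{red} is modelled on \cite{EL15}. That paper allows any $\Q$-rank but needs the maximality of $A$. The following is immediate.

\begin{corollary}\label{cor}
Let $\GG$ be $\Q$-almost simple of $\Q$-rank at most one, and let $A$ be of class-$\cA'$ and of higher rank. A Zariski dense ergodic measure of positive entropy is the Haar measure on an orbit of a finite index subgroup of $G$.
\end{corollary}

Theorem~\ref{main} contains \cite[Thm.~1.3]{EL23}, after the passage to a finite cover made in \cite[\S6.1]{EL23}. Indeed, a $\Q$-almost simple form of $\SL_2^k$ or $\PGL_2^k$ meets all the rank conditions above. A connected reductive $\Q$-subgroup of it is either a torus, or is $\Q$-almost simple and projects onto every absolutely simple factor (see \cite[\S7]{EL23}). So for higher rank and positive entropy, \ref{red} forces $\HH=\HH_I$ and $\mu$ is algebraic, while \ref{par} is the solvable case of that theorem.

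We make no claim about the zero entropy factor. For groups of higher local rank we also do not describe the measure along $B_u$ in case \ref{par}.

\subsection{Higher $\Q$-rank}
In higher $\Q$-rank the method needs a condition on $A$. We give one for the space of lattices.

\begin{theorem}[The space of lattices]\label{sln}
Let $X=\SL_n(\Z)\backslash\SL_n(\R)$. Let $A$ be a nontrivial closed group of positive diagonal matrices, and let $\fa\subset\R^n$ be the span of $\log A$. Suppose that for each root $t_i-t_j$ that is nonzero on $\fa$, its kernel in $\fa$ contains a vector $\beta$ with $\sum_{k\in J}\beta_k\ne0$ for all $\emptyset\neq J\subsetneq\{1,\dots,n\}$. Then every ergodic $\mu$ satisfies Theorem~\ref{main}\ref{red} with $\HH_R$ trivial. If $n$ is prime and $\mu$ has positive entropy, then $\mu$ is the Haar measure on $X$.
\end{theorem}

For $n\ge3$ no proper subsum vanishes identically on a wall $t_i=t_j$. So the hypothesis holds for the full diagonal group, which is the case of \cite{EKL}, and also for a generic two-dimensional subgroup of it.

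Without such a condition, Corollary~\ref{cor} is false in higher $\Q$-rank.

\begin{theorem}[A non-homogeneous measure]\label{example}
Let $K=\Q(\sqrt2)$, $\GG=\operatorname{Res}_{K|\Q}\SL_5$, $S=\{\infty\}$, $\Gamma=\SL_5(\Z[\sqrt2])$, and
\[
A=\{\diag(s,s,t,t,(st)^{-2}) : s,t\text{ totally positive units of }K\}\cong\Z^2 .
\]
There is an $A$-invariant and ergodic probability measure of positive entropy and full support which is not the Haar measure. It vanishes on $\Gamma Lg$ for every proper $\Q$-subgroup $\LL$ and every $g\in G$.
\end{theorem}

This measure is not virtually homogeneous and has no algebraic factor of rank one. Hence \cite[Conj.~4]{Li21} fails in the generality in which it is stated, even for positive entropy. Maucourant \cite{Mau} found a counterexample to the corresponding conjecture on orbit closures.

\subsection{Outline of the proofs}
Let $U$ be a coarse Lyapunov subgroup with weight $\chi$ and nontrivial leafwise measures. Let $P\le U$ be the Zariski closure of their support, and let $x=\Gamma g$ be typical.

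The starting point is an idea of \cite{EL23}, which builds on \cite{Bo,BL,EL18}. If $\mu$ has no unipotent invariance, then the $U$-orbit of $x$ returns extremely close to $x$ in all directions whose weight is not a multiple of $\chi$. For forms of $\SL_2^k$ the resulting lattice elements commute, and counting them gives a contradiction. For other groups there need be no contradiction, as Rees's example shows. We deduce instead that $gPg^{-1}$ is very well approximated by rational subgroups on which $A$ nearly has rank one (\S\ref{sec:fast}). This is a closing lemma in the spirit of \cite{EMV}.

The approximating subgroup may change with the scale, like the convergents of a Liouville number, and the main task is to exclude this (\S\ref{sec:approx}). We show that $P$ normalizes a minimal approximant with far greater accuracy than that of the approximation. This step adapts the linearization technique of Dani and Margulis \cite{DM} (see \cite{LMMS} for an effective version) to a measure with no unipotent invariance. For a semisimple approximant, linear algebra then improves the approximation itself, which is absurd unless it was exact. In $\Q$-rank one any other approximant determines a unique parabolic subgroup, and the same reasoning applies to that subgroup. Theorem~\ref{example} exploits the failure of this uniqueness in higher $\Q$-rank.

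Both steps rest on the recurrence statement of \S\ref{sec:rec}, which produces returns that avoid neighbourhoods of subvarieties of $P$.

\section{Preliminaries and notation}\label{sec:prelim}

In \S\S\ref{sec:prelim}--\ref{sec:fast} the group $\GG$ is connected and reductive and has no nontrivial $\Q$-characters, so $\Gamma$ is a lattice. Its $\Q$-rank is arbitrary.

\subsection{Leafwise measures and entropy}
We refer to \cite{EL10}, \cite[\S2]{EL18} and \cite[\S\S2--3]{EL23} for this subsection. For a nonzero weight $\chi$ of the adjoint representation, the coarse Lyapunov subgroup $U=G^{[\chi]}=\prod_vU_v$ is the exponential of the sum of the weight spaces of the positive multiples of $\chi$. Its leafwise measures $\mu_x^U$ are Radon measures on $U$, defined up to a scalar, and they satisfy
\begin{equation}\label{leaf}
e\in\supp\mu_x^U,\qquad \mu^U_{u.x}\,u\propto\mu^U_x,\qquad \mu^U_{b.x}\propto b\,\mu^U_x\,b^{-1}.
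\end{equation}
The second relation holds whenever $u\in U$ and $x,u.x$ lie in a fixed conull set. The third holds almost everywhere for each $b\in A$.

Let $\chi(b)>0$, and let $F\subset U$ be a bounded neighbourhood of $e$. Then $\frac1n\log\mu_x^U(b^nFb^{-n})$ converges almost surely to the entropy contribution $h_\mu(b,U)$, and $h_\mu(b,U)\le C_1\chi(b)$ with $C_1$ independent of $b$. For a countably generated $A$-invariant $\sigma$-algebra $\cA$ we have
\begin{equation}\label{add}
h_\mu(b\mid\cA)=\sum_{[\chi]:\,\chi(b)>0}h_\mu(b,G^{[\chi]}\mid\cA).
\end{equation}
Call $\cA$ \emph{$U$-saturated} if, on a conull set, points of one $U$-orbit lie in one atom of $\cA$. In that case $h_\mu(b,U\mid\cA)=h_\mu(b,U)$.

\subsection{Unipotent invariance}
We say that $\mu$ has \emph{unipotent invariance} if it is invariant under a nontrivial $A$-normalized subgroup $I=\prod_vI_v$ of a coarse Lyapunov subgroup, with each $I_v$ Zariski closed. Write $G_b^+$ for the unstable horospherical subgroup of $b$. We use two results from the literature. The first combines \cite[Lemmas~4.4 and~5.5]{EL23} with \eqref{add}; see also \cite[\S\S2--3]{EL18}.

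\begin{proposition}\label{quote1}
Suppose that $\mu$ has no unipotent invariance. Let $U$ be a coarse Lyapunov subgroup with nontrivial leafwise measures. Let $b\in A$ satisfy $G_b^+=U\ltimes V$, where $V$ is a product of coarse Lyapunov subgroups. Then the $\sigma$-algebra $\cA$ generated by $x\mapsto\mu_x^V$ is $A$-invariant and $U$-saturated, and $h_\mu(b\mid\cA)=h_\mu(b,U)$.
\end{proposition}

The second follows from the measure classification of Ratner \cite{Ra} and Margulis and Tomanov \cite{MT94,MT96,To}. It is derived in this form in \cite[Thm.~5.6]{EL23} and its proof.

\begin{proposition}\label{quote2}
Suppose that $\mu$ is invariant under a group $I$ as above. For almost every $x=\Gamma g$ there are a connected $\Q$-subgroup $\LL$ and a finite index subgroup $L'\le L$ with the following properties. The group $g^{-1}L'g$ contains $I$ and preserves $\mu$. The $I$-ergodic component at $x$ is the Haar measure on $\Gamma L'g$. Finally, $gAg^{-1}<N_G(\LL)$ and $\mu(\Gamma N_G(\LL)g)=1$.
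\end{proposition}

\subsection{Consequences of Poincar\'e recurrence}
Let $N_G^1(\LL)$ be the kernel of the character $\Delta(h)=\prod_v|\det(\Ad h_v|_{\operatorname{Lie}\LL})|_v$ of $N_G(\LL)$. Thus $B^1=N_G^1(\BB_u)$.

\begin{lemma}\label{soft}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item An $A$-equivariant measurable map from $X$ to a Grassmannian of an algebraic representation of $A$ over $\Q_v$ is almost surely equal to one $A$-invariant subspace.
\item If $\mu$ is Zariski dense, $gAg^{-1}<L$ and $\mu(\Gamma Lg)>0$, then $\LL=\GG$.
\item If $gAg^{-1}<N_G(\LL)$ and $\mu(\Gamma N_G(\LL)g)>0$, then there is $g'\in N_G(\LL)g$ with $g'Ag'^{-1}<N^1_G(\LL)$ and $\mu(\Gamma N_G^1(\LL)g')=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Distinct eigenvalues of $b\in A$ have distinct absolute values, so every $b$-orbit in the Grassmannian converges to a fixed point. By recurrence the map takes values in the fixed points. Hence it is invariant, and so constant.

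(b) The eigenvalues of $A$ generate a torsion-free group, so the Zariski closure of $A$ at each place is connected and $gAg^{-1}<\LL^\circ(\Q_S)$. One of the finitely many invariant sets $\Gamma\LL^\circ(\Q_S)lg$, $l\in L$, then has full measure.

(c) The character $\Delta$ is trivial on $\Gamma\cap N_G(\LL)$ by the product formula. So $\Gamma hg\mapsto\Delta(h)$ is defined almost everywhere, and each element of $A$ multiplies it by a constant. By recurrence these constants equal $1$, and by ergodicity the function is constant.
\end{proof}

\section{Generic recurrence along $U$}\label{sec:rec}

Fix $U=G^{[\chi]}$ and $a\in A$ with $\chi(a)>0$. Let $F_0\subset U$ be a bounded open symmetric neighbourhood of $e$, and put $F_n=a^nF_0a^{-n}$. After replacing $a$ by a power we have $F_n^3\subset F_{n+1}$. A \emph{polynomial} is a function $u\mapsto f(u_v)\in\Q_v$, for some $v\in S$, with $f$ a regular function. We measure its values with $|\cdot|_v$.

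\subsection{The supporting subgroup}
The next two lemmas are variants of facts from \cite{EK05,EL08}.

\begin{lemma}\label{P}
There is an $A$-normalized subgroup $P=P^{[\chi]}=\prod_v\exp\fp_v$ of $U$, with $\fp_v$ a Lie algebra over $\Q_v$, such that the following holds for almost every $x$. The measure $\mu_x^U$ is supported on $P$, and a polynomial that vanishes $\mu_x^U$-almost everywhere on $F_0$ vanishes on $P$. Moreover, if $u\in U$ and $x,u.x$ lie in a suitable conull set, then $u\in P$.
\end{lemma}

\begin{proof}
Fix $v$ and $d$. Let $J_x(n)$ be the space of polynomials on $U_v$, of degree at most $d$ in exponential coordinates, that vanish $\mu_x^U$-almost everywhere on $F_n$. It decreases with $n$, and by \eqref{leaf} we have $\dim J_{a.x}(n+1)=\dim J_x(n)$. Integrating over $x$ shows that $J_x(n)$ is almost surely independent of $n$. It is then $A$-equivariant, hence constant and $A$-invariant by Lemma~\ref{soft}(a).

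So the Zariski closure $P_v$ of the projection of $\supp\mu_x^U$ to $U_v$ is independent of $x$, is normalized by $A$, and contains $e$. By \eqref{leaf} we have $P_vu_v=P_v$ whenever $x$ and $u.x$ are typical. Such $u_v$ are Zariski dense in $P_v$, so $P_v$ is a group.
\end{proof}

A \emph{family} $\cF$ is a union, over $v\in S$, of finite-dimensional spaces of polynomials on $P_v$ that are stable under right translations and under conjugation by $a$. Put $\|f\|_n=\sup_{F_n\cap P}|f|$. By equivalence of norms there is $C_0\geq1$ with
\begin{equation}\label{doubling}
\|f\|_{n+1}\le e^{C_0}\|f\|_n\qquad(f\in\cF,\ n\in\Z).
\end{equation}

\begin{lemma}\label{null}
For almost every $x$, the zero set of every nonzero polynomial on $P$ is $\mu_x^U$-null.
\end{lemma}

\begin{proof}
Countably many families contain all polynomials, so fix one family $\cF$. Let $\theta(y)$ be the infimum of $\mu_y^U(F_0\cap\{f\ne0\})/\mu_y^U(F_0)$ over $f\in\cF$ with $\|f\|_0=1$. The infimum is attained, by lower semicontinuity, so $\theta>0$ almost everywhere by Lemma~\ref{P}. Hence the ergodic averages of $\theta$ under $a$ have a positive limit almost everywhere.

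Let $\nu=\mu_x^U$. Suppose that a compact set $Z\subset P$ with $\nu(Z)>0$ lies in the zero set of a nonzero $f\in\cF$. Any set $F_{-k}w$ is covered by $C$ sets of the form $F_{-k-1}w'$, with $C$ fixed. Each of these is contained in $F_{-k}z$ for each of its points $z$. Therefore $\int_{F_{-k}w}\nu(F_{-k}z)^{-1}d\nu(z)\le C$. By \eqref{leaf} and Fubini's theorem,
\[
\int_Z\theta(a^kz.x)\,d\nu(z)\le\int_Z\frac{\nu(F_{-k}z\setminus Z)}{\nu(F_{-k}z)}\,d\nu(z)\le C\nu(F_{-k}Z\setminus Z).
\]
The right side tends to $0$ as $k\to\infty$. Averaging over $k$ gives a contradiction.
\end{proof}

\subsection{Neighbourhoods of subvarieties}
We need a quantitative form of Lemma~\ref{null}. It serves in place of the decay condition of \cite{KLW}, and is proved by a porosity argument.

\begin{lemma}\label{decay}
Given a family $\cF$ and $\eta,\epsilon>0$, there are $c\in(0,1]$, $n_0$ and a set $X_0$ with $\mu(X_0)>1-\epsilon$ such that for all $x\in X_0$, $n\ge n_0$ and $f\in\cF$,
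\[
\mu_x^U\bigl\{u\in F_n\cap P:\ u.x\in X_0,\ |f(u)|<e^{-\eta n}\|f\|_n\bigr\}\le e^{-3cn}\mu_x^U(F_{n-1}).
\]
\end{lemma}

\begin{proof}
Given $\delta>0$, call $k\in\Z$ \emph{good for $y$} if every nonzero $f\in\cF$ satisfies
\[
\mu_y^U\{u\in F_{k+1}\cap P:|f(u)|\le2\delta\|f\|_{k+1}\}\le\tfrac1{16}\mu_y^U(F_k).
\]
This is the same as $0$ being good for $a^{-k}.y$. By Lemma~\ref{null} and compactness of the unit sphere of $\cF$, we may fix $\delta$ so that $0$ is good outside a set of measure $\epsilon/4$. Choose $\ell\ge1$ such that $|f(u)-f(e)|\le\delta\|f\|_0$ for all $f\in\cF$ and $u\in F_{-\ell}\cap P$. Put $\rho=\min(1/2,\eta/(2C_0))$ and $m=\lfloor\rho n/\ell\rfloor$.

By the ergodic theorem and Egorov's theorem there is a set $X_0$ of measure greater than $1-\epsilon$, on which \eqref{leaf} holds, with two further properties. For all large $n$, at least half of the $k\in[n-m\ell,n)$ are good for each $y\in X_0$. Also $\mu_y^U(F_{n+1})\le e^{o(n)}\mu_y^U(F_{n-1})$ uniformly on $X_0$.

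Let $\nu=\mu_x^U$ and let $Z$ be the set to be estimated. Consider the subsets $J\subset[n-m\ell,n)$ that lie in one residue class modulo $\ell$ and have $|J|\ge m/2$. There are at most $\ell2^m$ of them, and $Z$ is covered by the sets
\[
Z_J=\{z\in Z:\text{every }k\in J\text{ is good for }z.x\}.
\]
We claim that for large $n$ and $k\in J$,
\begin{equation}\label{porous}
\nu(F_{k-\ell}Z_J)\le\tfrac1{16}\nu(F_kZ_J).
\end{equation}

Write $f_z(u)=f(uz)$. For $z\in Z$ we have $\|f\|_n\le\|f_z\|_{n+1}$, so \eqref{doubling} gives $\|f\|_n\le e^{\eta n/2}\|f_z\|_{k+1}$. Choose a maximal set of points $z_i\in Z_J$ with the $F_kz_i$ disjoint. For each $z\in Z_J$ there is an $i$ with $F_kz\subset F_{k+1}z_i$. For $u\in F_{k-\ell}\cap P$ it follows that
\[
|f(uz)|\le|f(z)|+\delta\|f_z\|_k\le(e^{-\eta n/2}+\delta)\|f_{z_i}\|_{k+1}\le2\delta\|f_{z_i}\|_{k+1}.
\]
Since $k$ is good for $z_i.x$, the points of $F_{k+1}z_i$ at which $f$ obeys this bound have $\nu$-measure at most $\frac1{16}\nu(F_kz_i)$. Summing over $i$ proves \eqref{porous}.

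Applying \eqref{porous} to the elements of $J$ in increasing order gives $\nu(Z_J)\le16^{-m/2}\nu(F_{n+1})$. Hence $\nu(Z)\le\ell2^{-m}e^{o(n)}\nu(F_{n-1})$, which suffices.
\end{proof}

\subsection{Generic returns}

\begin{proposition}\label{returns}
Given a family $\cF$ and $\eta>0$, there is a measurable function $\omega:X\to(0,1]$ with the following property. Let $(\cY_n)$ be any sequence of finite collections of Borel subsets of $X$. Then for almost every $x$ the following holds for all sufficiently large $n$ with $|\cY_n|\le e^{\omega(x)n}$. If $x\in Y\in\cY_n$ and $f_1,\dots,f_{2|S|}\in\cF$, then there is $u\in F_n\cap P$ with
\[
u.x\in Y\qquad\text{and}\qquad|f_j(u)|\ge e^{-\eta n}\|f_j\|_n\quad\text{for all }j.
\]
\end{proposition}

\begin{proof}
It suffices to prove this on each set $X_0$ of Lemma~\ref{decay}, with $\omega=c$. Put $\vartheta=2|S|e^{-3cn}$. For $Y\in\cY_n$ let $Y'$ be the set of $x\in Y\cap X_0$ with
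\[
\mu_x^U\{u\in F_n:u.x\in Y\cap X_0\}\le\vartheta\,\mu_x^U(F_{n-1}).
\]
By Lemma~\ref{decay} the required $u$ exists for every $x\in(Y\cap X_0)\setminus Y'$.

We bound $\mu(Y')$ by the method of \cite[Lemma~4.2]{EL23}. Let $m_U$ be the Haar measure of $U$, and put $Q=F_{n-1}$. By \cite[\S3]{EL23}, the measure $\mu\times m_U$ disintegrates along the orbits $\{(u.x,uq):u\in U\}$ into measures proportional to $\mu_x^U$. Restrict it to $X\times Q^2$. At $(x,q)\in Y'\times Q$, the conditional measure of $Y'\times Q$ is
\[
\frac{\mu_x^U\{u\in Qq^{-1}:u.x\in Y'\}}{\mu_x^U(Q^2q^{-1})}\le\vartheta,
\]
because $Qq^{-1}\subset F_n$ and $Q\subset Q^2q^{-1}$. Thus $\mu(Y')\le\vartheta\,m_U(Q^2)/m_U(Q)\ll e^{-3cn}$. Sum over $Y\in\cY_n$ and over the $n$ with $|\cY_n|\le e^{cn}$, and apply the Borel--Cantelli lemma.
\end{proof}

\section{Rational approximations to $P$}\label{sec:approx}

From now on assume $P\neq\{e\}$. Let $\fg$ be the Lie algebra of $\GG$ over $\Q$, with a basis in which $\Ad\Gamma$ has entries in $\cO_S$. Let $\cM=\operatorname{End}(\fg)$, and identify $\fg'=[\fg,\fg]$ with $\ad\fg\subset\cM$. A subscript $v$ on a rational vector space denotes extension of scalars to $\Q_v$. We use maximum norms. A dot denotes the action on $\cM_v$ and $\bigwedge\fg_v$ induced by the adjoint action.

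Let $\cF$ be the family spanned by the matrix coefficients of the groups $P_v$ in these representations. Proposition~\ref{returns} applies to vector-valued polynomials by selecting a coordinate of largest norm. Fix a basis $\mathcal B_v$ of $\fp_v$ consisting of weight vectors. Let $\lambda>0$ be the least value at $a$ of a weight of $U$. If $f(u)=u_v\cdot y$, then differentiating $u\mapsto f(a^nua^{-n})$ at $e$ gives
\begin{equation}\label{growth}
\|Z\cdot y\|\ll e^{-\lambda n}\|f\|_n\qquad(Z\in\mathcal B_v,\ n\ge0).
\end{equation}
We also fix a Borel choice of representatives $x=\Gamma g(x)$.

\subsection{Heights and envelopes}
The height $\hgt$ of a rational vector or matrix is $1$ plus the logarithm of the largest numerator or denominator of its entries, in absolute value. The height of a rational subspace is that of its primitive integral Pl\"ucker vector. All dimensions below are bounded, so there are $e^{O(t)}$ subspaces of height at most $t$. If $w$ is a Pl\"ucker vector of $W$ with entries in $\cO_S$, then
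\[
\hgt W\le1+\sum_{v\in S}\log\|w\|_v,\qquad\dist(y,W_v)\asymp\|y\wedge w\|_v/\|w\|_v .
\]

By Cramer's rule, $W$ has a basis and defining equations of height $O(\hgt W)$. Likewise the kernel and image of a rational matrix $T$ have height $O(\hgt T)$, and
\begin{equation}\label{cramer}
\dist(y,(\ker T)_v)\le e^{O(\hgt T)}\|Ty\|_v .
\end{equation}
In particular, a vector within $\delta$ of both $W_v$ and $W'_v$ is within $e^{O(\hgt W+\hgt W')}\delta$ of their intersection.

A \emph{scale} is a sequence of integers $N=N_i\to\infty$. We consider sequences of objects indexed by $i$. We suppress the index, and understand all assertions to hold for large $i$. A rational object is \emph{low} if its height is $o(N)$. Sums, intersections, brackets, centralizers and normalizers of low subspaces are low, and a nonzero low vector has norm $e^{o(N)}$ at each place. A quantity is \emph{exponentially small} if it is at most $e^{-cN}$ for some $c>0$. It is \emph{superexponentially small} if this holds for every $c>0$.

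For $g\in G$ and a rational subalgebra $\fh\subset\fg'$, put
\[
\delta_g(\fh)=\max_{v\in S}\ \max_{Z\in\mathcal B_v}\dist(g_v\cdot Z,\fh_v).
\]

\begin{definition}
An \emph{envelope} at $g$, for the scale $N$, is a low sequence of subalgebras $\fl\subset\fg'$ of constant dimension with $\delta_g(\fl)$ exponentially small, such that no subsequence of the scale admits such a sequence of smaller dimension.
\end{definition}

Since $\delta_g(\fg')=0$, every scale has a subsequence that admits an envelope. Envelopes are nonzero, and they remain envelopes along subsequences. They have two further properties.
\begin{enumerate}[label=(E\arabic*),leftmargin=*]
\item\label{E1} If $\fh$ is a low subalgebra and $\delta_g(\fh)$ is exponentially small, then $\fl\subset\fh$.
\item\label{E2} For every $c>0$ there is $\tau>0$ such that no rational subalgebra $\fh\subsetneq\fl$ has both $\hgt\fh\le\tau N$ and $\delta_g(\fh)\le e^{-cN}$.
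\end{enumerate}
For \ref{E1}, consider $\fl\cap\fh$. If \ref{E2} failed, we could pick counterexamples for $\tau=1,\frac12,\frac13,\dots$ at increasing indices, and these would contradict minimality.

\subsection{Envelopes are almost normalized}
Write $\nor(\fl)$ for the normalizer of $\fl$ in $\fg'$.

\begin{proposition}\label{normal}
For almost every $x$, and every envelope $\fl$ at $g=g(x)$ for any scale, $\delta_g(\nor(\fl))$ is superexponentially small.
\end{proposition}

\begin{proof}
\emph{The null set.} Let $\Omega$ belong to a countable exhaustion of $G$ by compact sets, and let $c,\tau,\epsilon>0$ be rational. For an integer $N$ and a rational subalgebra $\fl$, let $Y(N,\fl)$ be the set of $x$ for which $g=g(x)$ satisfies:
\begin{itemize}
\item $g\in\Omega$ and $\delta_g(\fl)\le e^{-2cN}$;
\item no rational subalgebra $\fh\subsetneq\fl$ has $\hgt\fh\le\tau N$ and $\delta_g(\fh)\le e^{-cN}$.
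\end{itemize}
Let $\cY_n$ consist of the sets $Y(N,\fl)$ with $N\le n^2$ and $\hgt\fl\le\epsilon n$. Then $|\cY_n|\le n^2e^{O(\epsilon n)}$. Let $x$ satisfy Proposition~\ref{returns} for all these countably many sequences $(\cY_n)$ and all rational $\eta$.

\emph{The choice of $n$.} Let $\fl$ be an envelope at $g=g(x)$. By \ref{E2} there are $\Omega,c,\tau$ with $x\in Y(N,\fl)$. Let $w$ be the primitive Pl\"ucker vector of $\fl$, and put $w_v=g_v^{-1}\cdot w$. By \eqref{cramer}, applied to $y\mapsto y\cdot w$, it suffices to show that $Z\cdot w_v$ is superexponentially small for all $v$ and $Z\in\mathcal B_v$. Suppose instead that one of these vectors has norm at least $e^{-CN}$ along a subsequence. Define
\[
f_v(u)=u_v\cdot w_v,\qquad f'_v(u)=(Z\wedge u_v\cdot w_v)_{Z\in\mathcal B_v},
\]
\[
s(n)=\max_v\max\bigl(\|f_v\|_n,\ e^{2cN}\|f'_v\|_n\bigr).
\]
Since $P_v$ normalizes $\fp_v$ and $\delta_g(\fl)\le e^{-2cN}$, we have $s(0)\le e^{o(N)}$. By \eqref{growth}, $s(n)\gg e^{\lambda n-CN}$.

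Fix $\sigma\in(0,1)$, small in terms of $c$ and $\tau$. Let $n\geq0$ be least with $s(n)\ge e^{\sigma N}$. Then \eqref{doubling} gives
\[
s(n)\le e^{\sigma N+C_0},\qquad\frac{\sigma N}{2C_0}\le n\le\frac{(C+2)N}\lambda .
\]
Fix $\eta$ so small that $|S|\eta n\le\sigma N/2$. Then fix $\epsilon$ so small that $|\cY_n|\le e^{\omega(x)n}$. As $\fl$ is low, $Y(N,\fl)\in\cY_n$. So there is $u\in F_n\cap P$ with $u.x\in Y(N,\fl)$ and
\begin{equation}\label{generic}
\|f_v(u)\|\ge e^{-\eta n}\|f_v\|_n,\qquad\|f'_v(u)\|\ge e^{-\eta n}\|f'_v\|_n\qquad(v\in S).
\end{equation}

\emph{The return normalizes $\fl$.} Write $g'=g(u.x)=\gamma gu^{-1}\in\Omega$ with $\gamma\in\Gamma$. Then $f_v(u)=g_v'^{-1}\gamma\cdot w$, and hence
\begin{equation}\label{size}
e^{-\eta n-o(N)}\le\|\gamma\cdot w\|_v\ll e^{\sigma N}\qquad(v\in S).
\end{equation}
Thus $\hgt(\gamma\cdot\fl)=O(\sigma N)$. Moreover
\[
\delta_{g'}(\gamma\cdot\fl)\ll\max_v\|f'_v(u)\|/\|f_v(u)\|\le e^{-2cN+2\sigma N}.
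\]
We also have $\delta_{g'}(\fl)\le e^{-2cN}$. So $\fh=\fl\cap\gamma\cdot\fl$ has height $O(\sigma N)$ and satisfies $\delta_{g'}(\fh)\le e^{-2cN+O(\sigma N)}$. The implied constants in the last sentence depend only on $\dim\GG$ and $|S|$. For small $\sigma$, the definition of $Y(N,\fl)$ therefore forces $\fh=\fl$.

\emph{The contradiction.} Now $\gamma\cdot w=tw$ for an $S$-unit $t$. By \eqref{size} we have $|t|_v\ge e^{-\eta n-o(N)}$ for all $v\in S$. The product formula then gives $|t|_v\le e^{(|S|-1)\eta n+o(N)}$. Since $f_v(u)=t\,g_v'^{-1}\cdot w$ and $\delta_{g'}(\fl)\le e^{-2cN}$, both $\|f_v(u)\|$ and $e^{2cN}\|f'_v(u)\|$ are at most $|t|_ve^{o(N)}$. By \eqref{generic},
\[
e^{\sigma N}\le s(n)\le e^{|S|\eta n+o(N)}\le e^{\sigma N/2+o(N)},
\]
which is absurd.
\end{proof}

\subsection{Linear algebra}

\begin{lemma}\label{linear}
Let $Z\in\cM_v$ be a fixed nilpotent matrix. Let $\fk\subset\cM$ be a low Lie subalgebra with commutant $\cC\subset\cM$, and suppose that $\dist(Z,\fk_v)$ is exponentially small.
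\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item For low $y\in\cC$, the number $\tr(Zy)$ is exponentially small.
\item If $\fk$ is semisimple and $Z$ is superexponentially close to the normalizer of $\fk_v$, then $Z$ is superexponentially close to $\fk_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Jordan normal form, $Z=[D,Z]$ for a fixed $D\in\cM_v$. Hence $\tr(Zy)=\tr(D[Z,y])$, which proves (a).

In (b) we have $\cM=\cC\oplus[\fk,\cM]$, and the normalizer of $\fk$ in $\cM$ is $\fk\oplus\cC$. Let $Q$ be the projection onto $\cC$ along $[\fk,\cM]$. It is low, it commutes with $[y,\cdot\,]$ for $y$ in the normalizer, and $Q\circ[y,\cdot\,]=0$ for $y\in\fk$. Put $T=[Z,\cdot\,]$. Then $QT$ is exponentially small and $[T,Q]$ is superexponentially small.

The operator $T$ does not depend on the index, so we may fix $T'$ with $TT'T=T$. Then
\[
TQ=QTQ+[T,Q]Q=(QT)\,T'\,(TQ)+[T,Q]Q .
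\]
The first term on the right has norm at most $\frac12\|TQ\|$. Therefore $TQ$ is superexponentially small, and so are $QT$ and $Q(Z)=-QT(D)$. Since $(\fk\oplus\cC)\cap\ker Q=\fk$, the claim follows from \eqref{cramer}.
\end{proof}

For a rational ideal $\fs\subset\fg'$, let $\pr:\fg'\to\fs$ be the projection along the complementary ideal.

\begin{lemma}\label{nil}
Let $\fl$ be an envelope and $\fk=\pr\fl$. Let $\fn$ be the sum of $[\fk,\rad\fk]$ and the centre of $\fk$. Then $\fn$ is low, consists of nilpotent matrices, and is normalized by $\nor(\fk)$. It is zero only if $\fk$ is semisimple.
\end{lemma}

\begin{proof}
The radical is the orthogonal complement of $[\fk,\fk]$ for the Killing form of $\fk$, so $\fn$ is low. Only the nilpotence still needs proof. Let $\cC$ be the commutant of $\fk$. The low subspace $\fk_0=\{y\in\fk:\tr(y\,\cC)=0\}$ contains $[\fk,\fk]$, so it is a subalgebra. By Lemma~\ref{linear}(a), applied to the matrices $\pr(g_v\cdot Z)$, the number $\delta_g(\pr^{-1}\fk_0)$ is exponentially small. So $\fk_0=\fk$ by \ref{E1}. A central element $y\in\fk$ therefore has $\tr y^j=0$ for all $j\ge1$, and is nilpotent. Finally, $[\fk,\rad\fk]$ acts nilpotently in every representation of $\fk$.
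\end{proof}

\subsection{There are no Liouville approximations}

\begin{proposition}\label{onto}
Let $\mu$ be Zariski dense, and let $\fs$ be a $\Q$-simple ideal of $\fg'$ with $\pr\fp_v\ne0$ for some $v$. The following holds for almost every $x$, with $g=g(x)$. If $\fs$ has $\Q$-rank at most one, or if all envelopes at $g$ are semisimple, then every envelope at $g$ projects onto $\fs$.
\end{proposition}

\begin{proof}
\emph{Exact containment.} Let $\fl(g)$ be the smallest rational subalgebra with $\delta_g(\fl(g))=0$. We have $\fl(\gamma gb)=\gamma\cdot\fl(g)$ for $\gamma\in\Gamma$ and $b\in A$. So the maps $\Gamma g\mapsto g_v^{-1}\cdot\fl(g)_v$ are well defined and equivariant. By Lemma~\ref{soft}(a) they are constant, with $A$-invariant values.

There are only countably many rational subalgebras. Hence $\fl(g(x))$ equals a fixed $\fl_0$ on a set of positive measure. If $g,g_0$ are the representatives of two typical points of this set, then $gg_0^{-1}$ and $g_0Ag_0^{-1}$ normalize $\fl_0$. By Lemma~\ref{soft}(b), $\fl_0$ is an ideal, and so it contains $\fs$. Therefore, almost surely,
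\[
\delta(\fh):=\delta_g(\pr^{-1}\fh)>0\quad\text{for every proper rational subalgebra }\fh\subset\fs .
\]

\emph{Liouville sequences.} Call a sequence of proper rational subalgebras $\fh\subset\fs$ \emph{Liouville} if $N(\fh)=\lfloor-\log\delta(\fh)\rfloor$ tends to infinity and $\hgt\fh=o(N(\fh))$. If the projection of an envelope is proper along a subsequence, then it is Liouville. So it suffices to show that no Liouville sequence exists.

Let $\fh$ be one. Take an envelope $\fl$ for a subsequence of the scale $N=N(\fh)$, and put $\fk=\pr\fl$. By \ref{E1} we have $\fk\subset\fh$, so $\delta(\fk)\ge e^{-N-1}$. By Proposition~\ref{normal}, the matrices $\pr(g_v\cdot Z)$ are superexponentially close to the normalizer of $\fk$ in $\fs$. Lemma~\ref{linear}(b) now shows that $\fk$ is not semisimple. This finishes the proof if all envelopes are semisimple. It also finishes the proof if $\fs$ has $\Q$-rank zero, since by Lemma~\ref{nil} the ideal $\fn\subset\fk$ contains a nonzero low nilpotent element $y$.

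\emph{Rank one.} Let $\fs$ have $\Q$-rank one. Two distinct proper rational parabolic subalgebras of $\fs$ are opposite, and their intersection contains no nonzero rational nilpotent element. So $y$ lies in exactly one of them. This is its Jacobson--Morozov parabolic
\[
\fb(y)=\sum_{j\ge0}\ker(\ad y)^{j+1}\cap\operatorname{im}(\ad y)^j\subset\fs ,
\]
and the formula shows that it is low. By \cite{BT}, the normalizer of $\fn$ in $\fs$ lies in a proper rational parabolic subalgebra, which must be $\fb(y)$. Hence $\delta(\fb(y))$ is superexponentially small.

We have proved that every Liouville sequence $\fh$ contains, along a subsequence, a nonzero nilpotent $y$ such that $\fb(y)$ is Liouville and $N(\fb(y))/N(\fh)\to\infty$. Apply this once more, now to $\fb(y)$. We obtain $y'\in\fb(y)$ with $N(\fb(y'))/N(\fb(y))\to\infty$. But $\fb(y')=\fb(y)$ by uniqueness, a contradiction.
\end{proof}

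\section{Fast recurrence forces rank one}\label{sec:fast}

In this section $\mu$ has no unipotent invariance. Let $\fm_v$ be the sum of the weight spaces of $\fg'_v$ with weights in $\R\chi$. Let $\Psi$ be the set of weights of the spaces $\cM_v$ that lie outside $\R\chi$.

Choose $\pi_v\in\cM_v$ acting by a scalar on each weight space of $\fg_v$, with two scalars equal exactly when the weights differ by an element of $\R\chi$. The commutant of $\pi_v$ is the sum of the weight spaces of $\cM_v$ with weights in $\R\chi$. It contains $\Ad U_v$ and meets $\fg'_v$ in $\fm_v$.

The next lemma is the entropy argument in the proof of \cite[Thm.~4.3]{EL23}, recast so that Proposition~\ref{returns} applies.

\begin{lemma}\label{cover}
Suppose $\Psi\neq\emptyset$. Let $K\subset X$ be compact and let $\kappa,\epsilon>0$. There are collections $\cY_n$ of at most $e^{\epsilon n}$ Borel sets such that almost every $x\in K$ lies in a member of $\cY_n$ for all large $n$. If $u\in U$ and $x,u.x$ lie in the same member of $\cY_n$, then $u.x=xh$, where $h$ lies in a fixed bounded subset of $G$ and $\|[\Ad h_v,\pi_v]\|\ll e^{-\kappa n}$ for all $v$.
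\end{lemma}

\begin{proof}
In the dual of the span of the weights, choose $\beta$ with $\chi(\beta)=0$ and $\psi(\beta)\ne0$ for all $\psi\in\Psi$. The image of $A$ in this space contains a lattice. So there is $b\in A$ with $\chi(b)>0$ whose direction is as close to that of $\beta$ as we wish. Then $G_b^+=U\ltimes V$, where $V$ corresponds to the weights that are positive at $\beta$. With $r=\min_{\psi\in\Psi}|\psi(b)|$, we may also arrange that $4C_1\kappa\chi(b)\le\epsilon r$. Let $\cA$ be as in Proposition~\ref{quote1}, so that $h_\mu(b\mid\cA)\le C_1\chi(b)$.

There is a countable partition $\xi$ of finite entropy with the following property; see \cite[\S7]{EL10} and the proof of \cite[Thm.~4.3]{EL23}. If $x\in K$ and $x'$ lie in the same atom of $\xi_m=\bigvee_{|j|\le m}b^j.\xi$, then $x'=xh$, with $b^jhb^{-j}$ in a fixed bounded set for all $|j|\le m$. Take $m=\lceil\kappa n/r\rceil$. The components of $\Ad h_v$ with weights in $\Psi$ are then $O(e^{-\kappa n})$, and hence so is $[\Ad h_v,\pi_v]$.

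The entropy of $b$ relative to $\cA$ is the same for almost all $b$-ergodic components, since $A$ is abelian and acts ergodically. The relative Shannon--McMillan--Breiman theorem thus gives, for almost every $x$ and all large $n$,
\[
\mu_x^{\cA}([x]_{\xi_m})\ge e^{-3mC_1\chi(b)}\ge e^{-\epsilon n}.
\]
List the atoms of $\xi_m$ in order of decreasing $\mu_x^\cA$-measure, breaking ties by a fixed enumeration. For $j\le e^{\epsilon n}$, let $Y_{n,j}$ be the set of typical $x\in K$ whose own atom is the $j$th in this list. Since $\cA$ is $U$-saturated, $x$ and $u.x$ have the same list. If both lie in $Y_{n,j}$, they therefore lie in the same atom of $\xi_m$. Take $\cY_n=\{Y_{n,j}\}_j$.
\end{proof}

\begin{proposition}[Closing]\label{closing}
For almost every $x$ and every envelope $\fl$ at $g=g(x)$, the following holds along a subsequence. For every low $y\in\fl$ and every $v\in S$, the distance from $g_v^{-1}\cdot y$ to $\fm_v$ is exponentially small.
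\end{proposition}

\begin{proof}
If $\Psi=\emptyset$ there is nothing to prove. Otherwise let $x$ be typical for Lemma~\ref{cover}, and for Proposition~\ref{returns} with $\eta=\lambda/2$ applied to the collections of that lemma. Here $\kappa,\epsilon$ range over the positive rationals and $K$ over a countable exhaustion of $X$.

Put $\Pi_v=g_v\cdot\pi_v$. Among all subsequences, choose a low subspace $W\subset\cM$ of least dimension such that each $\Pi_v$ is exponentially close to $W_v$. Say the distances are at most $e^{-2cN}$, with $c$ rational. As in \ref{E2}, there is $\tau>0$ such that no proper subspace of $W$ of height at most $\tau N$ is within $e^{-cN}$ of every $\Pi_v$.

Fix a small rational $\sigma>0$. Put $n=\lceil\sigma N\rceil$ and $\kappa=2c/\sigma$, and take $\epsilon\le\omega(x)$. Let $Y\in\cY_n$ contain $x$. Suppose that $u\in F_n$ and $u.x\in Y$. With $h$ as in Lemma~\ref{cover}, we have $\gamma=ghug^{-1}\in\Gamma$ and $\hgt(\Ad\gamma)=O(n)$. Since $\Ad u_v$ commutes with $\pi_v$,
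\[
\|[\Ad\gamma,\Pi_v]\|\le e^{-2cN+O(\sigma N)} .
\]
By \eqref{cramer}, the subspace $\{w\in W:[\Ad\gamma,w]=0\}$ has height $O(\sigma N)$ and is within $e^{-2cN+O(\sigma N)}$ of every $\Pi_v$. The implied constants do not depend on $\sigma$. So for small $\sigma$ this subspace is all of $W$.

Let $w$ belong to a low basis of $W$, and put $f(u)=u_vg_v^{-1}\cdot w$. We have shown that every return $u$ as above satisfies $f(u)=h_v^{-1}g_v^{-1}\cdot w$, so that $\|f(u)\|\le e^{o(N)}$. Proposition~\ref{returns} gives $\|f\|_n\le e^{\lambda n/2+o(N)}$. By \eqref{growth}, $[g_v\cdot Z,w]$ is exponentially small for all $Z\in\mathcal B_v$.

By \eqref{cramer} and \ref{E1}, it follows that $\fl$ centralizes $W$. Hence $[y,\Pi_v]$ is exponentially small for every low $y\in\fl$. This is the claim, because $\fm_v$ is the kernel of the fixed linear map $[\,\cdot\,,\pi_v]$ on $\fg'_v$.
\end{proof}

\begin{theorem}[Rank one factors]\label{rankone}
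Let $\mu$ be Zariski dense and without unipotent invariance. Let $\fs$ be a $\Q$-simple ideal of $\fg'$ to which $P^{[\chi]}$ projects nontrivially. Suppose that $\fs$ has $\Q$-rank at most one, or that almost surely all envelopes are semisimple. Then all weights of $A$ on the spaces $\fs_v$ lie in $\R\chi$.
\end{theorem}

\begin{proof}
Take a typical $x$ and an envelope $\fl$ at $g=g(x)$. By Proposition~\ref{onto}, each fixed $y\in\fs$ is the projection of a low element of $\fl$. The projection commutes with the adjoint action and preserves $\fm_v$. By Proposition~\ref{closing}, the fixed vector $g_v^{-1}\cdot y$ is arbitrarily close to $\fm_v$. Hence $\fs_v\subset\fm_v$.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{main}}

Translating $\mu$ and conjugating $A$, we may assume that the hull is $(\HH,e)$.

\subsection{The reductive case}\label{sec:red}
Suppose that $\HH$ lies in no proper parabolic $\Q$-subgroup. Then it is reductive by \cite{BT}, and its centre contains no $\Q$-split torus. So $\Gamma_H=\Gamma\cap H$ is a lattice in $H$, and we regard $\mu$ as a Zariski dense measure on $\Gamma_H\backslash H$.

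Let $\HH_I$ be the product of those $\Q$-almost simple factors $\HH_j$ of $\HH$ for which a finite index subgroup of $H_j$ preserves $\mu$. Then (I) holds. Let $\HH'$ be the product of the other factors and the connected centre. Let $\phi:\HH\to\bar\HH=\HH/\HH_I$ be the quotient map, and let $\bar\mu$ be the image of $\mu$ on the arithmetic quotient $\phi(\Gamma_H)\backslash\bar H$. It is ergodic under the closure of $\phi(A)$, which is of class-$\cA'$.

\begin{lemma}\label{quotient}
The measure $\bar\mu$ is Zariski dense and has no unipotent invariance.
\end{lemma}

\begin{proof}
Let $(\LL,\bar g)$ be a hull of $\bar\mu$. Almost every point of $\Gamma_H\backslash H$ has a representative $h$ with $\phi(h)\in L\bar g$. Fix one such $h_0$. Then $h_0Ah_0^{-1}$, and $hh_0^{-1}$ for every other such $h$, lie in $\phi^{-1}(\LL)(\Q_S)$. So $\LL=\bar\HH$ by Lemma~\ref{soft}(b).

Suppose that $\bar\mu$ has unipotent invariance. Lift the invariance group to an $A$-normalized unipotent group $I<H'$. Let $\mu'$ be the average of the finitely many $H_I$-translates of $\mu$; it is $A$-invariant. The fibres of the map to $\phi(\Gamma_H)\backslash\bar H$ are $H_I$-orbits of finite volume, so $\mu'$ is the only $H_I$-invariant measure with image $\bar\mu$. Hence $\mu'$ is $I$-invariant.

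The density $d\mu/d\mu'$ is bounded and $A$-invariant, and some element of $A$ contracts $I$. By the Mautner phenomenon the density is $I$-invariant, and therefore so is $\mu$. The group provided by Proposition~\ref{quote2} is normal in $\HH$, by Lemma~\ref{soft}(b). It thus contains every $\Q$-almost simple factor to which $I$ projects nontrivially. Such a factor lies in both $\HH_I$ and $\HH'$, a contradiction.
\end{proof}

Identify the Lie algebras of $\HH'$ and $\bar\HH$. Let $\HH_R$ be the product of the $\Q$-almost simple factors of $\HH'$ to which at least one of the groups $P^{[\chi]}$ of $\bar\mu$ projects nontrivially. Let $\HH_Z$ be the product of the remaining factors of $\HH'$ and the connected centre.

Each $\Q$-almost simple factor of $\HH$ maps with finite kernel to a $\Q$-simple factor of the adjoint group of $\GG$, so it has $\Q$-rank at most one. Theorem~\ref{rankone} gives (R).

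Let $\cA$ be the $\sigma$-algebra pulled back from the arithmetic quotient of $\HH/\HH_I\HH_R$. Every $P^{[\chi]}$ acts trivially on that quotient. By the last assertion of Lemma~\ref{P}, $\cA$ is saturated for every coarse Lyapunov subgroup. So \eqref{add} gives $h_{\bar\mu}(b\mid\cA)=h_{\bar\mu}(b)<\infty$ for all $b\in A$, and the Abramov--Rokhlin formula yields (Z).

\subsection{The parabolic case}
Suppose that $\HH$ lies in a proper parabolic $\Q$-subgroup $\BB$. Then $X$ is not compact, and Lemma~\ref{soft}(c) gives $g'$ with $g'Ag'^{-1}<B^1$ and $\mu(\Gamma B^1g')=1$. We may again assume $g'=e$. If $\GG$ is $\Q$-almost simple, then $\BB$ is minimal and its group of $\Q$-characters has rank one. In that case $\Gamma\cap B^1$ is cocompact in $B^1$, by reduction theory.

Now make the further assumptions of \ref{par}. Then $\BB$ is a minimal parabolic subgroup over each $\Q_v$, so all unipotent elements of $B$ lie in $B_u$. Since $\mu(\Gamma B)=1$, a typical leafwise measure is carried by countably many cosets of $B$. By Lemma~\ref{null}, one of these cosets contains $P^{[\chi]}$. Hence $P^{[\chi]}\le B_u$ for every $\chi$.

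Suppose that $\mu$ has no unipotent invariance. By \eqref{add} there is $\chi$ with $P^{[\chi]}\ne\{e\}$. By \ref{E1}, an envelope at a typical $g$ lies in a $\Gamma$-conjugate of $\operatorname{Lie}\BB_u$. So it contains a nonzero low nilpotent element $y$.

On each simple factor of each $\fg_v$ the weights span at most a line. As $A$ has higher rank, some simple factor $\mathfrak f$ of some $\fg_v$ has a weight outside $\R\chi$. Then $\mathfrak f\cap\fm_v$ is the centralizer of a maximal split torus in $\mathfrak f$, and it contains no nonzero nilpotent element. On the other hand, $\fg$ is a Lie algebra over a number field and $\mathfrak f$ is one of its completions. By the product formula, the component of $y$ in $\mathfrak f$ has norm at least $e^{-o(N)}$. Normalize the $\mathfrak f$-component of $g_v^{-1}\cdot y$ and take a limit. By Proposition~\ref{closing} we obtain a nonzero nilpotent element of $\mathfrak f\cap\fm_v$, a contradiction.

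So $\mu$ is invariant under a nontrivial group $I$ as in Proposition~\ref{quote2}. It lies in some $P^{[\chi]}$, and hence in $B_u$. Apply that proposition at a typical point $\Gamma g'$ with $g'\in B^1$. The $I$-ergodic component at this point is supported on the compact orbit $\Gamma B_ug'$, so $\LL\le\BB_u$. The group $L$ is then divisible, so $L'=L$. This proves Theorem~\ref{main}.\qed

\section{The space of lattices}

\begin{proof}[Proof of Theorem~\ref{sln}]
Conjugate $A$ so that the hull is $(\HH,e)$. Suppose that $\HH$ preserves a proper nonzero subspace of $\Q^n$. By Lemma~\ref{soft}(c), applied to the unipotent radical of the stabilizer, $A$ has determinant one on this subspace. Then a proper subsum vanishes on $\fa$, contrary to the hypothesis. So $\HH$ is irreducible on $\Q^n$, and \S\ref{sec:red} applies except for the proof of (R).

We show that all the groups $P^{[\chi]}$ of $\bar\mu$ are trivial. Suppose that one is not. The weight $\chi$ is the restriction of a root, so we can choose $\beta\in\fa\cap\ker\chi$ as in the hypothesis. Note that $\beta$ centralizes $\fm_\infty$. Fix $b\in A$ such that every proper subsum has the same sign at $\log b$ as at $\beta$.

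\emph{Envelopes are almost surely semisimple.} Let $x=\Gamma g$ be typical, with $g\in H$ lying over the chosen representative in $\bar H$. Suppose that an envelope there is not semisimple along a subsequence. We view it inside $\operatorname{Lie}\HH'\subset\mathfrak{sl}_n$. Lemma~\ref{nil} and Proposition~\ref{closing} give a nonzero low nilpotent matrix $y$ with $[g\beta g^{-1},y]$ exponentially small. Let $w$ be the primitive Pl\"ucker vector of $\ker y\subset\Q^n$. The centralizer of $y$ preserves the line through $w$. So by \eqref{cramer} there are real numbers $s$ such that $(\beta-s)g^{-1}w$ is exponentially small.

Thus, along a subsequence, $g^{-1}w$ is exponentially close to one eigenspace of $\beta$, and it has norm $e^{o(N)}$. The eigenvalue is a proper subsum, so one of $b^{\pm1}$, say $b$, contracts this eigenspace. For small fixed $\sigma>0$ we get $\|b^tg^{-1}w\|\to0$, uniformly for $\sigma N\le t\le2\sigma N$. By Mahler's criterion, $b^t.x$ eventually avoids any given compact set for all these $t$. This contradicts the ergodic theorem at $x$.

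\emph{There is no rank one factor.} Theorem~\ref{rankone} now shows that $\beta$ centralizes a $\Q$-simple ideal $\fs$ of $\operatorname{Lie}\HH$. Since $\HH$ is irreducible on $\Q^n$, the irreducible constituents of $\mathbb C^n$ under $\fs$ are Galois conjugate. They therefore have a common dimension $m\ge2$, and $m$ divides the multiplicity of every eigenvalue of $\beta$. Taking a fraction $1/m$ of the coordinates in each eigenspace gives a proper subsum equal to $\tr\beta/m=0$. This contradiction shows that $\HH_R$ is trivial.

Finally let $n$ be prime and let $\mu$ have positive entropy. The hypothesis excludes $n=2$. By (Z), $\HH_I$ is nontrivial. Its constituents in $\mathbb C^n$ have a common dimension greater than one, so it is absolutely irreducible and $\HH=\HH_I$. By a theorem of Gabber \cite[Thm.~1.6]{Katz}, an irreducible semisimple subalgebra of $\mathfrak{sl}_n(\mathbb C)$, for $n$ an odd prime, is either $\mathfrak{sl}_n(\mathbb C)$ or preserves a nondegenerate quadratic form. In the second case $\beta$ would have a zero coordinate. So $\HH_I=\SL_n$ and $\mu$ is the Haar measure.
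\end{proof}

\section{A non-homogeneous measure of positive entropy}

We prove Theorem~\ref{example} by a category argument in the style of Sigmund \cite{Si}, applied to measures of the type found by Rees. Let $R=K\otimes\R=\R^2$, so that $G=\SL_5(R)$. Let $E_{ij}\cong R$ be the root subgroups, and put $E=E_{13}$.

Call $x\in\Gamma\backslash\SL_5(K)$ a \emph{rational point}. Its stabilizer $A_x$ has finite index in $A$, and acts on the two-torus $xE$ through a cyclic group of hyperbolic automorphisms. The $A$-invariant measures on $xAE$ are the averages over $A/A_x$ of the $A_x$-invariant measures on $xE$. By \cite{EKW}, each of them is a limit of ergodic measures on $xAE$ whose entropies converge to its entropy.

Fix $a\in A$ acting nontrivially on $E$. Fix $h_0>0$ smaller than the entropy of $a$ for the Haar measure on $xAE$, which does not depend on $x$. Let $\cR$ be the set of $A$-invariant probability measures $\nu$ with $h_\nu(a)>h_0$ that are supported on $xAE$ for some rational $x$.

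\begin{lemma}[Perturbation]\label{perturb}
Let $x$ be rational, let $\nu\in\cR$ be supported on $xAE$, and let $\cU$ be a weak$^*$ neighbourhood of $\nu$. Let $E'$ be one of $E_{32},E_{25},E_{54},E_{41}$. Then the rational points $x'\in xE'$ for which $x'AE$ supports a member of $\cU\cap\cR$ are dense in $xE'$.
\end{lemma}

\begin{proof}
Choose an integer $q\geq1$ such that the elements of all $E_{ij}$ with entry in $\Lambda=q\Z[\sqrt2]$ fix $x$. We may assume that $\nu$ arises from an ergodic $A_x$-invariant measure $\nu_0$ on the cover $R/\Lambda$ of $xE$.

The group $A_x$ acts on $E'$ through the powers of a unit $\varepsilon=(\theta,\theta^{-1})$ with $\theta>1$. For $\beta=(\beta_1,\beta_2)\in\Lambda$ put $y_m=\beta/(1-\varepsilon^{-m})\in K$. Then $y_m\to(\beta_1,0)$, and these limits are dense in $R/\Lambda$ as $\beta$ varies. Moreover
\begin{equation}\label{ym}
\varepsilon^{-m}y_m+\beta=y_m,\qquad|\varepsilon^{-j}y_m|\ll_\beta\theta^{-\min(j,m-j)}\quad(0\le j\le m).
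\end{equation}
Let $x_m\in xE'$ be the rational point with coordinate $y_m$. It suffices to find $A_x$-invariant measures on $x_mAE$ that converge to the image of $\nu_0$ and lose no entropy in the limit. We then average them over $A/A_x$.

\emph{The commuting case.} The groups $E_{25}$ and $E_{54}$ commute with $E$. Take the product of $\nu_0$ with the uniform measure on the finite orbit of $y_m$ in $R/\Lambda$. The second factor tends to $\delta_0$ by \eqref{ym}.

\emph{The Heisenberg case.} Each of $E_{32}$ and $E_{41}$ generates with $E$ a Heisenberg group over $R$, whose centre commutes with $A$. The orbit of $x$ under this group is finitely covered by a nilmanifold with points $[u,z,y]$, where $u,z\in R/\Lambda$, $y\in R$, and
\[
[u,z,y]=[u,z+\beta'u,y+\beta']\qquad(\beta'\in\Lambda).
\]
Here $u$ is the coordinate on $E$, $y$ that on $E'$, and $z$ is central. The $E$-orbit of $[0,0,y]$ is $\{[u,yu,y]:u\in R\}$. The group $A_x$ acts through the powers of $T[u,z,y]=[\varepsilon u,z,\varepsilon^{-1}y]$. Let $h$ be the entropy of $\varepsilon$ for $\nu_0$.

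Call $u\in R$ a \emph{$\delta$-path to $d\in\Lambda$} if $|u|\le\delta$ and $|\varepsilon^mu-d|\le\delta$. The orbits of two $\delta$-paths to the same $d$ stay $2\delta$-close for $m$ steps. By Katok's entropy formula \cite{Ka} and the ergodic theorem, there are $e^{m(h-o(1))}$ uniformly separated orbit segments of length $m$ in $R/\Lambda$ whose empirical measures tend to $\nu_0$. By specification we can alter $o(m)$ steps at either end so that they begin and end near $0$. This gives numbers $\delta_m\to0$ and sets $D_m\subset\Lambda$ with $|D_m|\ge e^{m(h-o(1))}$. Each $d\in D_m$ has a $\delta_m$-path, and the empirical measures of these paths tend to $\nu_0$ uniformly.

For $d=(d',d'')\in R$ put $|d|_m=\max(\theta^{-m}|d'|,|d''|)$, so that $|d|_m\le2\delta_m$ on $D_m$. For a bounded sequence $(d_k)_{k\in\Z}$, the equation
\[
u_{k+1}=\varepsilon^mu_k-d_k
\]
has a unique bounded solution, given by geometric series. For large $m$ it satisfies $\sup|u_k|\le2\sup|d_k|_m$.

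Choose integers $\ell=\ell_m\to\infty$ with $\ell\delta_m\to0$. For $\ell\nmid k$, let the $d_k$ be independent and uniform in $D_m$. For $\ell\mid k$, put $d_k=-(d_{k-1}+\dots+d_{k-\ell+1})$. Every sum of consecutive $d_k$ then has $|\cdot|_m\le4\ell\delta_m$. By linearity, every sum of consecutive $u_k$ has norm at most $8\ell\delta_m$.

The random point $p=[u_0,y_mu_0,y_m]$ lies over $x_mE$. By \eqref{ym}, for $k\ge0$ and $0\le j<m$,
\[
T^{km+j}p=[\varepsilon^ju_k,\ z_k,\ \varepsilon^{-j}y_m],\qquad z_k=y_mu_0+\beta(u_1+\dots+u_k)=O_\beta(\ell\delta_m).
\]
Let $\nu_m$ be a weak$^*$ limit point of the averages of the law of $p$ under $T$. It is $T$-invariant and lies over the compact set $x_mAE$. Each $u_k$ is an $8\ell\delta_m$-path to $d_k$, so the last display and \eqref{ym} show that $\nu_m\to\nu_0$.

The $u$-marginal of $\nu_m$ is the average of $m\ell$ successive images of the law of $u_0\bmod\Lambda$. Since all $u_k$ are small, $u_0\bmod\Lambda$ determines the sequence $(d_k)$. Hence
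\[
h_{\nu_m}(T)\ge(1-1/\ell)\,m^{-1}\log|D_m|\ge h-o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
Let $\bar\cR$ be the closure of $\cR$ in the Polish space of probability measures on $X$. Entropy is upper semicontinuous along sequences of invariant measures that converge to a probability measure; see \cite[\S2]{Li21}. So every $\nu\in\bar\cR$ has $h_\nu(a)\ge h_0$. The ergodic measures form a $G_\delta$ subset of $\bar\cR$, which is dense by the remarks before the lemma. The measures other than the Haar measure of $X$ form a dense open subset.

Let $\cU\subset\bar\cR$ be open and nonempty. Let $\Sigma$ be the set of rational $x$ for which $xAE$ supports a member of $\cU\cap\cR$. The closure of $\Sigma$ is nonempty and $E_{13}$-invariant. By Lemma~\ref{perturb} it is also invariant under $E_{32},E_{25},E_{54}$ and $E_{41}$. These five groups generate $G$, so $\Sigma$ is dense in $X$.

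Given a nonempty open set $O\subset X$, choose $x\in\Sigma\cap O$ and a member of $\cU\cap\cR$ on $xAE$. Mixing it with a small multiple of the Haar measure on $xAE$ gives $\nu\in\cU$ with $\nu(O)>0$. Thus the open condition $\nu(O)>0$ is dense in $\bar\cR$. By Baire's theorem there is an ergodic $\mu\in\bar\cR$ of full support which is not the Haar measure.

Suppose that $\mu(\Gamma Lg)>0$ for a proper $\Q$-subgroup $\LL$. Take $\LL$ connected and of least dimension. It is nontrivial because $\mu$ has no atoms. For $b\in A$, the set $\Gamma Lg\cap\Gamma Lgb$ is a countable union of translated orbits of the groups $L\cap\gamma L\gamma^{-1}$, $\gamma\in\Gamma$. By minimality it is null, unless $\Gamma Lg=\Gamma Lgb$ and $gbg^{-1}$ normalizes $\LL$. So a finite index subgroup of $gAg^{-1}$ normalizes $\LL$. Since the eigenvalues are positive, all of $gAg^{-1}$ does.

By Lemma~\ref{soft}(c), $\mu$ is carried by a set $\Gamma N_G^1(\LL)g'$. This set is closed, because $N_G^1(\LL)$ is the stabilizer, up to sign, of a rational vector. It is Haar-null, because $\LL$ is not normal. This contradicts the full support of $\mu$.
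\end{proof}

\end{document}
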